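\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathcal C}\newcommand{\E}{\mathcal E}\newcommand{\m}{\mathfrak m}
\newcommand{\HH}{\mathbf H}\newcommand{\eps}{\varepsilon}\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\re}{Re}
\title{Uniqueness of tangent flows in Lagrangian mean curvature flow:\\ special Lagrangian cones with smooth links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
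We show that a tangent flow of Lagrangian mean curvature flow is unique if it is a multiplicity-one cone with smooth embedded link. This holds in every dimension, in $\CC^n$ and in compact K\"ahler--Einstein manifolds. The cone need not be integrable or stable, its link may be disconnected, and the flow need not be exact or have zero Maslov class. For graded flows, cones with different Lagrangian angles may also cross or coincide. Both results come from a logarithmic Lojasiewicz inequality for the Gaussian area.
\end{abstract}
\begingroup\small\tableofcontents\endgroup

\section{Introduction}
\subsection{Main theorem}
In a K\"ahler--Einstein manifold, the mean curvature flow of a closed Lagrangian stays Lagrangian \cite{Smoczyk}. Thomas--Yau \cite{TY} and Joyce \cite{Joyce} proposed using this flow to decompose a Lagrangian in a Calabi--Yau manifold into special Lagrangians. Finite-time singularities cannot be avoided \cite{Neves13}, so the program requires a description of them. By Huisken's monotonicity formula \cite{Huisken}, each sequence of parabolic rescalings has a self-similar subsequential limit, called a tangent flow \cite{Ilmanen,White97}. Neves \cite{Neves07} shows that for zero-Maslov flows this limit is a static union of special Lagrangian cones. Whether it depends on the sequence is an open problem in general; see \cite[Section~2.1]{Sz}.

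For general mean curvature flows, uniqueness is known at multiplicity-one shrinkers that are compact (Schulze \cite{Schulze}), round cylinders (Colding--Minicozzi \cite{CM}), or asymptotically conical (Chodosh--Schulze \cite{CS}). These models are smooth. At a minimal cone with smooth link, Stolarski \cite{Stolarski} proves uniqueness when the mean curvature is bounded. Fang--Han \cite{FH} prove it for hypersurfaces under strict stability, a nonresonance condition, and a rigidity condition that forbids minimal surfaces approaching the cone rapidly at infinity. The analogue of the last condition fails for the simplest Lagrangian singularity, because of the Lawlor neck.

In the Lagrangian setting, Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} treat two transverse planes for rational zero-Maslov flows of surfaces. Li--Sz\'ekelyhidi \cite{LS} consider exact flows in $\CC^n$ with bounded Lagrangian angle. They prove uniqueness at \emph{integrable} multiplicity-one cones with smooth \emph{connected} link, and at special Lagrangian unions of transverse planes in $\CC^2$. Chang--Qiu--Zhang \cite{CQZ} treat two transverse planes with different angles for closed rational zero-Maslov flows in $\CC^n$; in that case the curvature stays bounded. These results leave open non-integrable cones, disconnected links in general when $n\ge3$, and tangent flows with nonisolated singularities or higher multiplicity.

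For stationary varifolds, uniqueness of a multiplicity-one tangent cone with smooth link is due to Allard--Almgren \cite{AA} in the integrable case and to Simon \cite{Simon} in general. Li \cite{Li} studies special Lagrangian tangent cones with immersed links.

In this paper, we prove the analogue of Simon's theorem for Lagrangian mean curvature flow. For graded flows we also allow crossings and multiplicity.

\paragraph{Main result.}
Let $n\ge2$, and let $L_t\subset M$, $0\le t<T<\infty$, be a smooth mean curvature flow of immersed Lagrangians without boundary. We always assume one of the following.
\begin{itemize}
\item $M$ is a compact K\"ahler--Einstein manifold of complex dimension $n$, and $L_t$ is closed.
\item $M=\CC^n$, and the flow is proper in spacetime with uniformly bounded area ratios.
\end{itemize}
Fix $x_0\in M$. Embed $M$ isometrically in $\R^d$ with $x_0=0$, and identify $T_0M$ with $\CC^n$. In the second case we take $\R^d=\CC^n$. Areas are counted with multiplicity. In both cases the area ratios of $L_t$ in $\R^d$ are bounded by a constant $\Lambda$; in the first this follows from the monotonicity formula.

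\begin{thm}[Uniqueness of tangent flows]\label{thm:main}
Suppose that one tangent flow at $(x_0,T)$ is a static multiplicity-one cone $\C$ with smooth closed embedded link. Then every tangent flow at $(x_0,T)$ equals $\C$. Moreover, $L_t$ converges smoothly to a limit $L_T$ in a punctured neighborhood of $x_0$, and $\varrho^{-1}L_T\to\C$ smoothly away from the vertex as $\varrho\to0$.
\end{thm}

We call the flow \textbf{graded} if $M$ has a parallel holomorphic volume form $\Omega$ and $\Omega|_{L_t}=e^{i\theta}\vol_{L_t}$ for a bounded smooth real function $\theta$. Every closed zero-Maslov flow in a Calabi--Yau manifold is graded, since $\theta$ solves the heat equation. The \textbf{rescaled flow} and its \textbf{graded measure} on $\R^d\times\R$ are
\[
N_s:=e^{s/2}L_{T-e^{-s}},\qquad \m(N_s):=(X,\theta)_\#\mu_{N_s},
\]
where $X$ is the position vector and $\mu_{N_s}$ is the area measure.

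A \textbf{regular graded cone} $\C$ is a finite family of special Lagrangian cones $\C_j\subset\CC^n$, with angles $\theta_j$ and smooth closed connected embedded links $\Sigma_j$, such that
\begin{equation}\label{eq:regular}
\Sigma_i\cap\Sigma_j=\varnothing\quad\text{whenever }i\ne j\text{ and }\theta_i=\theta_j.
\end{equation}
We put $\m(\C):=\sum_j\mu_{\C_j}\otimes\delta_{\theta_j}$. Cones with different angles may intersect in any way, and may have the same support.

\begin{thm}[Crossing cones]\label{thm:graded}
Suppose that the flow is graded and that $\m(N_{s_i})\to\m(\C)$ along one sequence $s_i\to\infty$, where $\C$ is a regular graded cone. Then $\m(N_s)\to\m(\C)$ as $s\to\infty$. In particular, the tangent flow at $(x_0,T)$ is unique.
\end{thm}

\begin{cor}\label{cor:examples}
For a graded flow, the tangent flow at $(x_0,T)$ is unique in each of the following cases.
\begin{enumerate}
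\item[(a)] One limit of $\m(N_s)$ is a finite union of graded planes, any two of which are transverse or have different angles.
\item[(b)] $M=\CC^3$, and either the Gaussian density is less than $2$, or it is less than $3$ and one limit of $\m(N_s)$ has at least two angles.
\end{enumerate}
\end{cor}

Case (a) includes, in every dimension, two planes with different angles meeting along a line. This is the blow-down of the Joyce--Lee--Tsui translators \cite{JLT}, which appear among Joyce's conjectural singularity models \cite{Joyce}.

For the quantitative statement, let $\HH$ be the mean curvature vector of $N\subset\R^d$, let $r:=|X|$, and set
\[
\rho:=(4\pi)^{-n/2}e^{-r^2/4},\quad \Phi:=\HH+\tfrac12X^\perp,\quad
F(N):=\int_N\rho,\quad G(N)^2:=\int_N|\Phi|^2\rho.
\]
We write $\Theta:=F(\C)$ for the Gaussian density.

\begin{thm}[Logarithmic Lojasiewicz inequality]\label{thm:loja}
In the setting of Theorem~\ref{thm:main} or Theorem~\ref{thm:graded}, there are positive constants $A,C,\eps_0$ and $s_0\ge2$ such that, for $s\ge s_0$,
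\begin{equation}\label{eq:loja}
|F(N_s)-\Theta|\le\frac{C\eps}{|\log\eps|^2}\qquad\text{whenever }\eps:=G(N_s)+Ae^{-s/2}\le\eps_0.
\end{equation}
Moreover, for $s\ge s_0$ and $\varphi\in C_c^\infty(\R^d)$,
\begin{equation}\label{eq:rate}
\int_s^\infty G(N_\sigma)\dd\sigma\le\frac C{\log s},\qquad
\Big|\int_{N_s}\varphi-\int_\C\varphi\Big|\le\frac{C_\varphi}{\log s}.
\end{equation}
\end{thm}

The inequality is two-sided and is proved on a single time slice, so it can also be used backward in time.

\begin{cor}\label{cor:ancient}
Let $L_t\subset\CC^n$, $t<0$, be a proper graded ancient flow with uniformly bounded area ratios, and put $N_s=e^{s/2}L_{-e^{-s}}$. If $\m(N_s)$ converges to a regular graded cone along one sequence $s_i\to-\infty$, then it converges to that cone as $s\to-\infty$.
\end{cor}

We do not treat cones for which the part with a single angle has a singular link or higher multiplicity, and we do not claim that the rate in \eqref{eq:rate} is optimal.

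\subsection{Strategy and organization}
The starting point is the idea of Fang--Han \cite{FH} that a Lojasiewicz inequality at a singular cone needs analyticity only on the link, because the Gaussian area can be recovered away from the vertex. They use rigidity to exclude concentration at the vertex. Here we allow concentration and use the Lagrangian angle to bound its cost.

\paragraph{(A) Reading the Gaussian area on one sphere.}
A version of the radial first-variation identity in \cite[Section~2.3]{FH} expresses $F(N)$ through the slice of $N$ by one sphere. The error is of order $G^2+\mathcal J$, where
\[
\mathcal J:=\int_N\frac{|X^\perp|^2}{(1+r^2)^2}\rho.
\]
For a general submanifold, $G$ does not control $\mathcal J$, since $\HH$ and $X^\perp/2$ can cancel.

\paragraph{(B) The flux of the angle.}
For a Lagrangian in $\CC^n$, we have $2J\Phi=JX^\perp-2\nabla\theta$, and the Gaussian divergence of $JX^\perp$ is $\langle\Phi,JX\rangle$. Hence $\theta$ solves a scalar elliptic equation whose data have size $G$. This bounds the energy of $\theta$ between any two level sets. We convert these bounds into a \emph{linear} local estimate
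\[
\|\HH\|_{L^p}+\|X^\perp\|_{L^p}\le CG,\qquad p=1+\tfrac1{2n},
\]
which needs no regularity of $N$ beyond area bounds. The conversion is modeled on the estimates of Boccardo--Gallou\"et \cite{BG} for measure data. Since $N$ may have thin necks, $\theta$ must be allowed to cluster at several values, as in Menne's Poincar\'e inequalities \cite{Menne}. Far from the origin we only know that $\int|X^\perp|^2\rho\le CG$. The quartic decay of the weight in $\mathcal J$ then gives the factor $|\log\eps|^{-2}$.

\paragraph{(C) Links that are not graphs.}
Following Neves \cite{Neves07}, we separate crossing cones by cutting along level sets. The slices of the pieces have boundary and need not be graphs. Proposition~\ref{prop:link} extends Simon's inequality to such slices, with first variation small only in $L^p$. As in \cite{FH}, we fit a reference link from the analytic reduced family and keep its residual mean curvature in the estimate.

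\paragraph{(D) Finite length and uniqueness.}
For a monotone area excess $E$, inequality \eqref{eq:loja} gives $\eps\ge cE|\log E|^2$. This is weaker than every power inequality. It still gives finite length, because $1/|\log E|$ is a desingularizing function in the sense of Kurdyka \cite{Kurdyka}. A first-exit argument, as in \cite{Simon,FH}, completes the proof.

\paragraph{Organization.}
Section~\ref{sec:prelim} contains (A) and the standard tools. Section~\ref{sec:static} carries out (B) and (C). Section~\ref{sec:main} proves the three theorems and Corollary~\ref{cor:ancient}, and Section~\ref{sec:examples} proves Corollary~\ref{cor:examples}.

\section{Preliminary estimates}\label{sec:prelim}
Balls are Euclidean balls in $\R^d$, centered at $0$ unless a center is displayed. We write $|S|$ for the area of $S$ in its own dimension, and $\Div_\rho V:=\rho^{-1}\Div_N(\rho V)$. Throughout,
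\[
p:=1+\tfrac1{2n},\qquad p':=p/(p-1)=2n+1.
\]
The area-ratio bound gives $\int_Nr^k\rho\le C_k\Lambda$ for every $k\ge0$. Together with $G(N)<\infty$, this justifies the integrations by parts on noncompact $N$.

\subsection{Admissible Lagrangians}
After scaling $M$, fix a smooth $(n,0)$-form $\Omega$ on $M\cap B_2$ with modulus one on unitary frames. For graded flows we take the parallel form. The same letter denotes the corresponding form on each dilate $\tau^{-1}M$, extended to vectors of $\R^d$ by orthogonal projection. Its Euclidean derivative along $\tau^{-1}(M\cap B_1)$ is $O(\tau)$.

Fix a circle $\T:=\R/\ell\mathbb Z$, where $\ell$ is a positive integer multiple of $\pi$, and a nondegenerate closed arc $I_*\subset\T$. A constant $\eta_*\in(0,1)$ will be chosen in Proposition~\ref{prop:Lp}. For $0<\lambda\le1/10$, we say that $(N,\theta)$ is \textbf{$\lambda$-admissible} if:
\begin{itemize}
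\item $N$ is a properly immersed Lagrangian without boundary in $\tau^{-1}M$ for some $0<\tau\le\lambda$, with area ratios at most $\Lambda$ and $G(N)<\infty$;
\item $\theta:N\cap B_{1/\lambda}\to\T$ is smooth, and $\Omega=\pm e^{i\theta}$ on orthonormal frames of $N$;
\item $\theta^{-1}(I_*)\subset B_{\eta_*}$.
\end{itemize}
The last condition permits a nonzero Maslov class carried by loops passing near the origin. We put
\[
\eps:=G(N)+\lambda.
\]
Constants may depend on $M,\Omega,\Lambda,\ell,I_*$ and on the cone, but not on $N$ or $\lambda$.

\begin{lem}\label{lem:V}
Let $(N,\theta)$ be $\lambda$-admissible and put $\beta:=|\Phi|+C\lambda$. There is a smooth tangent field $V$ such that, on $N\cap B_{1/\lambda}$,
\[
|V|\le r,\qquad|\Div_\rho V|\le r\beta,\qquad|V-2\nabla\theta|\le2\beta,\qquad|\HH|\le|\nabla\theta|+C\lambda.
\]
\end{lem}
\begin{proof}
Let $\hat X,\hat\HH,\hat\Phi$ be the components of $X,\HH,\Phi$ tangent to $\tau^{-1}M$. Then $\hat\HH$ is the mean curvature of $N$ in $\tau^{-1}M$, and $\HH=\hat\HH+O(\lambda)$. Differentiating $\Omega|_N=\pm e^{i\theta}\vol_N$ gives the usual formula $\hat\HH=J\nabla\theta+O(\lambda)$, where the error comes from $\nabla\Omega$. This proves the last inequality.

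Let $V:=(J\hat X)^\top=J\hat X^\perp$; in $\CC^n$ this field is dual to the Liouville form. Then $|V|\le r$ and $2J\hat\Phi=V-2\nabla\theta+O(\lambda)$. The covariant derivative of $\hat X$ on $\tau^{-1}M$ is $\mathrm{Id}+O(\lambda r)$, so $\Div_N(J\hat X)=O(\lambda r)$. Therefore
\[
\Div_\rho V=\langle\hat\HH,J\hat X\rangle-\tfrac12\langle\hat X,J\hat X^\perp\rangle+O(\lambda r)
=\langle\hat\Phi,J\hat X\rangle+O(\lambda r).\qedhere
\]
\end{proof}

\subsection{Gaussian area and the isoperimetric inequality}
The next lemma is the radial identity of \cite[Section~2.3]{FH}, with the annular weight concentrated on one sphere.

\begin{lem}\label{lem:radial}
Let $N$ be admissible, and let $r_*\in(1,2)$ be a regular value of $r$ on $N$. Then
\[
\Big|F(N)-\frac1{|S^{n-1}|\,r_*^n}\int_{N\cap\partial B_{r_*}}|X^\top|\Big|\le C(\mathcal J+G^2).
\]
\end{lem}
\begin{proof}
The functions
\begin{align*}
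f_-(r)&:=r^{-n}e^{r^2/4}\int_0^r\sigma^{n-1}e^{-\sigma^2/4}\dd\sigma=\int_0^1u^{n-1}e^{r^2(1-u^2)/4}\dd u,\\
f_+(r)&:=-r^{-n}e^{r^2/4}\int_r^\infty\sigma^{n-1}e^{-\sigma^2/4}\dd\sigma
=-\frac2{r^2}\int_0^\infty\Big(1+\frac{4u}{r^2}\Big)^{\frac{n-2}2}e^{-u}\dd u
\end{align*}
both solve $nf+rf'-r^2f/2=1$, and $(f_--f_+)\rho=r^{-n}/|S^{n-1}|$. Let $f=f_-$ for $r<r_*$ and $f=f_+$ for $r>r_*$. The second expression for each function shows that
\[
|f|\le C(1+r^2)^{-1},\qquad|f'|/r\le C(1+r^2)^{-2}.
\]
Since $\Div_NX^\top=n+\langle\HH,X^\perp\rangle$, for $r\ne r_*$ we have
\[
\Div_\rho(fX^\top)=1-\frac{f'}r|X^\perp|^2+f\langle\Phi,X^\perp\rangle.
\]
Multiply by $\rho$ and apply the divergence theorem inside and outside $B_{r_*}$. The two boundary terms add up to the slice term in the statement. The last two terms on the right contribute at most $C\mathcal J+CG\sqrt{\mathcal J}$.
\end{proof}

\begin{lem}\label{lem:iso}
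There are dimensional constants $c_0,C>0$ with the following property. Let $D$ be an $n$-manifold with smooth boundary, properly immersed in $B_{\varrho+h}(x)$. If $|D|\le c_0h^n$, then
\[
|D\cap B_\varrho(x)|\le C\Big(|\partial D|+\int_D|\HH|\Big)^{n/(n-1)}.
\]
\end{lem}
\begin{proof}
Let $b$ be the quantity in parentheses and put $v(\sigma):=|D\cap B_\sigma(x)|$. The Michael--Simon inequality \cite{MS} and the coarea formula give $v^{(n-1)/n}\le C_n(b+v')$ almost everywhere. If $v(\varrho)^{(n-1)/n}>2C_nb$, then $(v^{1/n})'\ge1/(2nC_n)$ almost everywhere in $(\varrho,\varrho+h)$. Since $v$ is monotone, $|D|>(2nC_n)^{-n}h^n$.
\end{proof}

\subsection{Analytic reduction of a link}\label{sec:reduction}
Let $\Sigma\subset S^{d-1}$ be a closed, connected, oriented, embedded minimal submanifold of dimension $n-1$. Each nearby point of the sphere has the form $x=(\omega+z)/|\omega+z|$, where $\omega=:\Pi(x)\in\Sigma$ and $z=z(x)\in\R^d$ is normal to $\Sigma$ in the sphere at $\omega$. The graph of a small normal section $u$ has area
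\[
\mathcal A(u)=\int_\Sigma\mathsf A(\omega,u,\nabla u).
\]
The integrand $\mathsf A(\omega,z,\xi)$ is smooth, and analytic in $(z,\xi)$. At $(z,\xi)=0$, its first derivative in $(z,\xi)$ vanishes and its Hessian in $\xi$ is the identity.

Let $\mathcal G$ be the $L^2$ gradient of $\mathcal A$, let $K:=\ker D\mathcal G(0)$, and let $P_K$ be the $L^2$ projection onto $K$. We use the standard Lyapunov--Schmidt reduction \cite[Section~2]{Simon}, in the form of \cite[Section~2.2]{FH}. For small $a\in K$, the analytic implicit function theorem gives smooth sections $k(a)$ with
\[
P_Kk(a)=a,\qquad\|k(a)\|_{C^2}\le C|a|,\qquad q(a):=\mathcal G(k(a))\in K.
\]
The function $a\mapsto\mathcal A(k(a))$ is analytic with gradient $q(a)$. By Lojasiewicz's gradient inequality, there is $0<\kappa\le p-1$ such that
\begin{equation}\label{eq:finite}
\big|\mathcal A(k(a))-|\Sigma|\big|\le C|q(a)|^{1+\kappa}.
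\end{equation}

Put $\mathcal L_a:=D\mathcal G(k(a))$. For $1<l<\infty$, the map $(\phi,\chi')\mapsto(\mathcal L_0\phi+\chi',P_K\phi)$ is an isomorphism from $W^{2,l}\times K$ to $L^l\times K$. For $l=2$ and $l=n$, it stays uniformly invertible when $\mathcal L_0$ is replaced by $\mathcal L_a$ with $a$ small. Hence, for each smooth section $g$ and each $\chi\in K$, there are a smooth section $\phi$ and $\chi'\in K$ with
\begin{equation}\label{eq:bordered}
\begin{gathered}
\mathcal L_a\phi=g-\chi',\qquad P_K\phi=\chi,\\
\|\phi\|_{C^1}+|\chi'|\le C(\|g\|_{L^\infty}+|\chi|),\qquad\|\phi\|_{W^{1,2}}\le C(\|g\|_{L^2}+|\chi|).
\end{gathered}
\end{equation}

\section{Flux of the angle and non-graphical links}\label{sec:static}
This section contains the two main estimates, Propositions~\ref{prop:Lp} and \ref{prop:link}. Neither uses the flow.

\subsection{The mean curvature estimate}
We first bound the energy of $\theta$ between level sets.

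\begin{lem}\label{lem:flux}
Let $(N,\theta)$ be $\lambda$-admissible and put $Q:=\eps+\int_{\theta^{-1}(I_*)}|\nabla\theta|$. For every arc $I\subset\T$, including $I=\T$,
\[
\int_{\theta^{-1}(I)\cap B_{1/(2\lambda)}}|\nabla\theta|^2\rho\le CQ(|I|+Q).
\]
The constant does not depend on $\eta_*$.
\end{lem}
\begin{proof}
Let $0\le\zeta\le1$ be a cutoff supported in $B_{1/\lambda}$, equal to one on $B_{1/(2\lambda)}$, with $|D\zeta|\le4\lambda$. Set
\[
\Psi(I):=\int_{\theta^{-1}(I)}\zeta\langle V,\nabla\theta\rangle\rho.
\]
There is a Lipschitz function $f:\T\to[-1,1]$ with $f'=\mathbf 1_I/|I|-\mathbf 1_{I_*}/|I_*|$. Integration by parts and Lemma~\ref{lem:V} give
\[
\Big|\frac{\Psi(I)}{|I|}-\frac{\Psi(I_*)}{|I_*|}\Big|
=\Big|\int_Nf(\theta)\Div_\rho(\zeta V)\rho\Big|\le\int_Nr(\beta+4\lambda)\rho\le C\eps.
\]
On $\theta^{-1}(I_*)$ we have $|V|\le1$, so $|\Psi(I_*)|\le Q$. Thus $\Psi(I)\le CQ|I|$. Finally,
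\[
\langle V,\nabla\theta\rangle\ge2|\nabla\theta|^2-2\beta|\nabla\theta|\ge|\nabla\theta|^2-\beta^2,
\qquad\int_N\beta^2\rho\le C\eps^2.\qedhere
\]
\end{proof}

Taking $I=\T$ gives only $\|\nabla\theta\|_{L^2}\lesssim\sqrt Q$ for small $Q$. The next lemma recovers the full power of $Q$ in $L^p$.

\begin{lem}\label{lem:local}
Let $N$ be a properly immersed $n$-manifold without boundary in $B_2$, with $|N|\le2^n\Lambda$. Let $\theta:N\to\T$ be smooth and let $Q>0$. Suppose that
\[
|\HH|\le|\nabla\theta|+Q,\qquad\int_{\theta^{-1}(I)}|\nabla\theta|^2\le Q(|I|+Q)\quad\text{for all arcs }I.
\]
Then $\|\nabla\theta\|_{L^p(N\cap B_1)}\le CQ$.
\end{lem}
\begin{proof}
Fix a partition of $\T$ into at least $2n+2$ arcs of equal length $h_0\le1$. If $Q\ge h_0$, take $I=\T$ and apply H\"older's inequality. We may thus assume $Q<h_0$.

Let $I$ be an arc of length $h\in[Q,h_0]$. For $0\le k\le n$, let $I_k$ be the concentric arc of length $(2n-2k+1)h$, and put
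\[
D_k:=\theta^{-1}(I_k)\cap B_{2-k/n},\qquad m_k:=|D_k|.
\]
Call $I$ \emph{light} if $m_0\le c_0n^{-n}$, and \emph{heavy} otherwise. We claim that a light arc satisfies
\begin{equation}\label{eq:light}
m_k\le C(Q/h)^{k/(n-1)}\qquad(0\le k\le n).
\end{equation}
This is clear for $k=0$. Let $k<n$. By Cauchy--Schwarz, $\int_{D_k}(|\nabla\theta|+Q)\le C(m_kQh)^{1/2}$. The coarea formula and Sard's theorem give a regular value of $\theta$ in each component of $I_k\setminus I_{k+1}$ whose level set in $B_{2-k/n}$ has area at most $C(m_kQ/h)^{1/2}$. Apply Lemma~\ref{lem:iso} to the part of $D_k$ between these two level sets. Since $h\le1$, we get
\[
m_{k+1}\le C(m_kQ/h)^{n/(2n-2)}.
\]
Now \eqref{eq:light} follows by induction, because $n(k+n-1)\ge2(k+1)(n-1)$ for $k\le n-1$.

For a light arc, H\"older's inequality and \eqref{eq:light} with $k=n$ give
\begin{equation}\label{eq:terminal}
\int_{\theta^{-1}(I)\cap B_1}|\nabla\theta|^p\le(2Qh)^{p/2}m_n^{1-p/2}\le CQ^p(Q/h)^{\frac1{4n(n-1)}}.
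\end{equation}
The final bound also holds for every arc with $Q\le h<2Q$, since $m_n\le2^n\Lambda$.

Starting from the fixed partition, repeatedly bisect every heavy arc of length at least $2Q$. The process stops at a partition into arcs of length at least $Q$ that satisfy \eqref{eq:terminal}. In one generation the arcs $I_0$ overlap at most $2n+2$ times, so the area bound allows at most $C$ heavy arcs. Each generation therefore has at most $C$ arcs. The sum of \eqref{eq:terminal} over the final partition is bounded by a geometric series, and is at most $CQ^p$.
\end{proof}

\begin{prop}\label{prop:Lp}
If $\eta_*$ is small enough, then every $\lambda$-admissible $(N,\theta)$ satisfies
\begin{gather}
\int_{N\cap B_{1/(2\lambda)}}|\nabla\theta|^2\rho\le C(\eps+\eps^2),\label{eq:L2}\\
\big\||\nabla\theta|+|\HH|+|X^\perp|\big\|_{L^p(N\cap B_R)}\le Ce^{R^2}\eps\qquad\big(1\le R\le\tfrac1{2\lambda}-2\big).\label{eq:Lp}
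\end{gather}
If in addition $\eps$ is sufficiently small, then
\begin{equation}\label{eq:J}
\mathcal J\le C\eps/|\log\eps|^2.
\end{equation}
\end{prop}
\begin{proof}
Let $Q$ be as in Lemma~\ref{lem:flux}; it is finite. Cover $B_R$ by $CR^d$ unit balls centered in $B_R$. By Lemmas~\ref{lem:V} and \ref{lem:flux}, Lemma~\ref{lem:local} applies on each doubled ball, with $Ce^{(R+2)^2/4}Q$ in place of $Q$. Hence
\[
\|\nabla\theta\|_{L^p(N\cap B_R)}\le Ce^{R^2}Q,
\]
with $C$ independent of $\eta_*$. Taking $R=1$ gives $Q\le\eps+C(\Lambda\eta_*^n)^{1/p'}Q$. We fix $\eta_*$ so that this implies $Q\le2\eps$. Then \eqref{eq:L2} follows from Lemma~\ref{lem:flux}. Estimate \eqref{eq:Lp} follows from $|\HH|\le|\nabla\theta|+C\lambda$ and $X^\perp=2\Phi-2\HH$.

Let $\eps\le1$. The same two relations, \eqref{eq:L2}, and $\int_{N\setminus B_{1/(2\lambda)}}r^2\rho\le C\lambda$ show that $\int_N|X^\perp|^2\rho\le C\eps$. Since $|X^\perp|^{2-p}\le(1+r^2)^2$,
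\[
\mathcal J\le\int_{N\cap B_R}|X^\perp|^p+R^{-4}\int_N|X^\perp|^2\rho\le Ce^{2R^2}\eps^p+CR^{-4}\eps.
\]
Choose $R^2=|\log\eps|/(8n)$, which is allowed for small $\eps$ because $\lambda\le\eps$. The first term becomes $C\eps^{1+1/(4n)}$, and \eqref{eq:J} follows.
\end{proof}

\subsection{A Lojasiewicz inequality for non-graphical links}
We use the notation of Section~\ref{sec:reduction}. For an $\R^d$-valued function, $\nabla^\Gamma$ denotes its derivative along $\Gamma$. The proof below replaces the graph function by a signed sum over fibers. That such sums have bounded variation is an observation of Jerrard--Soner \cite{JS} and Ambrosio--Kirchheim \cite{AK}.

\begin{prop}\label{prop:link}
Given $\Sigma$ and $\Lambda_1,\gamma_0>0$, there are $\delta,C>0$ with the following property. Let $\eps,b\in(0,1]$. Let $\Gamma$ be a compact oriented $(n-1)$-manifold with boundary, immersed in $\{|z|\le\delta\}\subset S^{d-1}$, with $|\Gamma|\le\Lambda_1$ and $|\partial\Gamma|\le b$. Suppose that:
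\begin{enumerate}
\item[(i)] $\big|\int_\Gamma\Pi^*\vol_\Sigma-|\Sigma|\big|\le|\Sigma|/2$;
\item[(ii)] $\Pi|_\Gamma$ preserves orientation wherever the unoriented planes $T_x\Gamma$ and $T_{\Pi(x)}\Sigma$ are within distance $\gamma_0$;
\item[(iii)] there is $e\ge0$ with $\|e\|_{L^p(\Gamma)}\le\eps$ such that every smooth field $Y$ tangent to the sphere satisfies
\[
\Big|\int_\Gamma\Div_\Gamma Y\Big|\le\int_\Gamma e\,(|Y|+|\nabla^\Gamma Y|)+b\sup_\Gamma|Y|.
\]
\end{enumerate}
Then $\big||\Gamma|-|\Sigma|\big|\le C(\eps^{1+\kappa}+b)$.
\end{prop}
\begin{proof}
Fix a small $\gamma>0$ depending on $\Sigma$ and $\gamma_0$, and let $\delta\ll\gamma$. Constants in this proof do not depend on $\delta$. Brackets denote the $L^2(\Sigma)$ pairing.

\emph{Step 1: fitting.} For a smooth function $g$ on $\Gamma$ and almost every $\omega\in\Sigma$, let $\Pi_*g(\omega)$ be the sum of $\pm g(x)$ over the points $x\in\Gamma$ above $\omega$. The sign is that of the Jacobian of $\Pi|_\Gamma$. For every smooth $(n-2)$-form $\alpha$ on $\Sigma$, Stokes' theorem gives
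\begin{equation}\label{eq:stokes}
\int_\Sigma(\Pi_*g)\,d\alpha=\int_{\partial\Gamma}g\,\Pi^*\alpha-\int_\Gamma dg\wedge\Pi^*\alpha.
\end{equation}
In particular, the integer-valued function $\mathfrak d:=\Pi_*1$ has total variation at most $Cb$. By (i), its mean $\bar{\mathfrak d}$ lies in $[1/2,3/2]$, so $|\mathfrak d-1|\le2|\mathfrak d-\bar{\mathfrak d}|$. The Poincar\'e inequality gives $\|\mathfrak d-1\|_{L^1}\le Cb$.

Let $a:=P_K\Pi_*z$, so that $|a|\le C\delta$, and write $k=k(a)$, $q=q(a)$. Define
\[
y:=z-k\circ\Pi,\qquad u:=\Pi_*y,\qquad w:=|y|+|\nabla^\Gamma y|,\qquad\E:=b+\int_\Gamma w^2.
\]
On $\Gamma$ we have $|y|\le C\delta$ and $w\le C$. Moreover,
\begin{equation}\label{eq:fit}
|P_Ku|=|P_K((1-\mathfrak d)k)|\le C\delta b.
\end{equation}
If $P_\omega$ is the orthogonal projection onto the normal space of $\Sigma$ in the sphere, then
\begin{equation}\label{eq:Dy}
Dy=P_{\Pi(x)}+O(\delta)\quad\text{on }T_xS^{d-1}.
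\end{equation}

\emph{Step 2: one sheet.} By \eqref{eq:Dy} and (ii), near each interior point with $w\le\gamma$ the manifold $\Gamma$ is a positively oriented graph with slope $O(\gamma)$. The set $\{w>\gamma\}$ has area at most $C\E$. Let
\[
\Sigma^\circ:=\{\mathfrak d=1\}\setminus\Pi(\partial\Gamma\cup\{w>\gamma\}),\qquad\Gamma^\circ:=\Gamma\cap\Pi^{-1}(\Sigma^\circ).
\]
There is exactly one point of $\Gamma$ above each point of $\Sigma^\circ$. In almost every fiber, the number of points with $w\le\gamma$ is at most $\mathfrak d$ plus the number with $w>\gamma$. The area formula therefore gives
\begin{equation}\label{eq:bad}
|\Sigma\setminus\Sigma^\circ|+|\Gamma\setminus\Gamma^\circ|\le C\E.
\end{equation}
For $\omega\in\Sigma^\circ$, write the value and covariant derivative of the local graph as $k+v$ and $\nabla k+Z$. Extend $v$ and $Z$ by zero. Then $|v|\le C\delta$, and $|v|+|Z|$ is comparable to $w$ on $\Gamma^\circ$. Splitting \eqref{eq:stokes} for $g=y$ into $\Gamma^\circ$ and its complement, we obtain
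\begin{equation}\label{eq:BV}
\|u-v\|_{L^1}+|\nabla u-Z|(\Sigma)\le C\E,
\end{equation}
where $\nabla u$ is a measure. Let $\mathsf A'$ and $\mathsf A''$ be the first two derivatives of $\mathsf A$ in $(z,\xi)$ at $(k,\nabla k)$. Since $|\mathsf A'|\le C\delta$, \eqref{eq:BV} and \eqref{eq:fit} give
\begin{equation}\label{eq:linear}
\int_\Sigma\mathsf A'(v,Z)=\langle q,u\rangle+O(\delta\E)=O(\delta\E).
\end{equation}

\emph{Step 3: the residual and the height.} Given $g$ and $\chi$, take $\phi$ from \eqref{eq:bordered}, and put $B:=\|g\|_{L^\infty}+|\chi|$. Let $Y$ be the velocity of the deformation $z\mapsto z+\sigma\,\phi\circ\Pi$, with $\Pi$ fixed. On $\Gamma^\circ$, the divergence of $Y$ times the area element is the first variation of $\mathsf A$. Taylor's formula, \eqref{eq:bad}, \eqref{eq:BV}, and \eqref{eq:fit} give
\begin{align*}
\int_\Gamma\Div_\Gamma Y
&=\int_\Sigma\Big(\mathsf A'(\phi,\nabla\phi)+\mathsf A''\big((v,Z),(\phi,\nabla\phi)\big)\Big)+O(B\E)\\
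&=\langle q,\phi\rangle+\langle u,\mathcal L_a\phi\rangle+O(B\E)
=\langle q,\chi\rangle+\langle v,g\rangle+O(B\E).
\end{align*}
Put $\psi:=(|\phi|+|\nabla\phi|)\circ\Pi$. By (iii),
\[
|\langle q,\chi\rangle+\langle v,g\rangle|\le C\eps\|\psi\|_{L^{p'}(\Gamma)}+CB\E.
\]
Taking $g=0$ yields
\begin{equation}\label{eq:q}
|q|\le C(\eps+\E).
\end{equation}
Next take $\chi=0$, and let $g\to v$ in $L^2$ with $\|g\|_{L^\infty}\le C\delta$. Then $\psi\le1$, and \eqref{eq:bordered} and \eqref{eq:bad} give $\int_\Gamma\psi^{p'}\le\int_\Gamma\psi^2\le C\|g\|_{L^2}^2+C\E$. Since $\|v\|_{L^2}^2\le C\E$, we conclude that
\begin{equation}\label{eq:height}
\|v\|_{L^2}^2\le C\eps\E^{1/p'}+C\delta\E.
\end{equation}

\emph{Step 4: the tilt.} As in Allard's tilt estimate \cite{Allard}, now let $Y$ be the velocity of $z\mapsto z+\sigma y$. Then $|Y|\le C\delta$, $|Y|+|\nabla^\Gamma Y|\le Cw$, and $DY=Dy+O(\delta)$. By \eqref{eq:Dy},
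\[
\Div_\Gamma Y\ge|\nabla^\Gamma y|^2-C\delta.
\]
We use this on $\Gamma\setminus\Gamma^\circ$. On $\Gamma^\circ$, the uniform convexity of $\mathsf A$ in small $\xi$ gives
\[
\int_{\Gamma^\circ}\Div_\Gamma Y\ge\int_\Sigma\big(\mathsf A'(v,Z)+\tfrac12|Z|^2-C|v|^2\big).
\]
Add these bounds and use \eqref{eq:bad} and \eqref{eq:linear}. Then (iii) and \eqref{eq:height} give
\[
c\int_\Gamma w^2\le\int_\Gamma\Div_\Gamma Y+C\|v\|_{L^2}^2+C\delta\E\le C\eps\E^{1/p'}+C\delta\E.
\]
We fix $\delta$ so small that the last term can be absorbed in $\E$. Young's inequality gives
\begin{equation}\label{eq:excess}
\E\le C(\eps^p+b).
\end{equation}

\emph{Step 5: the area.} By Taylor's formula, \eqref{eq:bad}, and \eqref{eq:linear}, we have $|\Gamma|=\mathcal A(k)+O(\E)$. The conclusion follows from \eqref{eq:finite}, \eqref{eq:q}, and \eqref{eq:excess}, since $1+\kappa\le p$.
\end{proof}

\section{Lojasiewicz inequality and uniqueness}\label{sec:main}
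We first combine the preceding estimates on one time slice. We then show that the rescaled flow never leaves the neighborhood where the resulting inequality holds.

\subsection{The inequality on a time slice}
In this subsection, the angles $\theta_j$ of a regular graded cone lie in $\T$, and \eqref{eq:regular} is understood in $\T$. The measures $\m(N)$ and $\m(\C)$ are restricted to $B_3\times\T$.

\begin{prop}\label{prop:static}
For each regular graded cone $\C$, there are $\eps_0,C>0$ and a weak neighborhood $\mathcal U$ of $\m(\C)$ such that every $\lambda$-admissible $(N,\theta)$ with $\m(N)\in\mathcal U$ and $\eps\le\eps_0$ satisfies
\[
|F(N)-\Theta|\le C\eps/|\log\eps|^2.
\]
\end{prop}
\begin{proof}
The masses are uniformly bounded, so the weak topology is metrizable. It suffices to consider a sequence with $\eps\to0$ and $\m(N)\to\m(\C)$, and to prove the bound for its late terms with a fixed constant. We omit the index. By \eqref{eq:Lp}, the function $e:=|\nabla\theta|+|\HH|+|X^\perp|+\lambda$ satisfies $\|e\|_{L^p(N\cap B_3)}\le C\eps$.

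\emph{Step 1: separating the cones.} On $(\R^d\setminus\{0\})\times\T$, define
\[
h_j(X,\vartheta):=\big(\dist(X/r,\Sigma_j)^2+\dist(\vartheta,\theta_j)^2\big)^{1/2}.
\]
We also regard $h_j$ as a function on $N$, through $(X,\theta)$. By \eqref{eq:regular}, for a small fixed $\delta_*$ the sets $\{h_j\le2\delta_*\}$ are disjoint, and $h_j^2$ is smooth on the $j$th set. We also require that $X/r$ lie there in the tube of Proposition~\ref{prop:link}, for $\Lambda_1=2^{n+2}\Lambda$ and a small dimensional $\gamma_0$.

The compact set $\{1\le r\le2,\ \min_jh_j\ge\delta_*\}$ misses the support of $\m(\C)$. Cover it by finitely many products $B_h(x)\times I$ such that the closure of $B_{2h}(x)\times3I$ lies in $B_3\times\T$ and misses this support. The area of $N\cap B_{2h}(x)\cap\theta^{-1}(3I)$ tends to zero. By the coarea formula, each component of $3I\setminus I$ contains a regular value whose level set in $B_3$ has area at most $C\eps$. Lemma~\ref{lem:iso}, applied between these level sets, shows that
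\[
N^*:=N\cap\{1\le r\le2,\ \min\nolimits_jh_j\ge\delta_*\}
\quad\text{satisfies}\quad|N^*|\le C\eps^{n/(n-1)}\le C\eps^p.
\]
H\"older's inequality then gives $\int_{N^*}(1+|\nabla\theta|)\le C\eps^p$. Since $|\nabla h_j|\le C(1+|\nabla\theta|)$, we can choose regular values $\delta_j\in(\delta_*,2\delta_*)$ of $h_j$ such that, with
\[
W_j:=N\cap\{1\le r\le2,\ h_j\le\delta_j\},\qquad S_j:=N\cap\{1\le r\le2,\ h_j=\delta_j\},
\]
we have $|S_j|\le C\eps^p$.

By the coarea formula and Chebyshev's inequality, there is $r_*\in(1,2)$, regular for $r$ on $N$ and on every $S_j$, such that $|N\cap\partial B_{r_*}|\le\Lambda_1$ and
\begin{equation}\label{eq:slice}
\int_{N\cap\partial B_{r_*}}e^p+|N^*\cap\partial B_{r_*}|+\sum_j|S_j\cap\partial B_{r_*}|\le C\eps^p.
\end{equation}
Put $\Gamma_j:=r_*^{-1}(W_j\cap\partial B_{r_*})$. Then $|\partial\Gamma_j|\le C\eps^p$.

\emph{Step 2: orientation and degree.} Fix a real representative of $\theta_j$. On $W_j$, lift $\theta$ to a real function within $2\delta_*$ of it. Orient $W_j$ by $\Omega=e^{i\theta}\vol$ and $\C_j$ by $\Omega=e^{i\theta_j}\vol$. Orient their slices by placing the conormal $\nu:=X^\top/|X^\top|$ first.

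The form $\alpha_j:=\Pi(X/r)^*\vol_{\Sigma_j}$ is closed. By Stokes' theorem, its integrals over any two regular slices of $W_j$ differ by at most $C|S_j|\to0$. The average of these integrals over $1<r<2$ is $\int_{W_j}dr\wedge\alpha_j$. In the open annulus, the area measure of $W_j$ converges to that of $\C_j$, with convergence of total mass, and the first variation of $W_j$ tends to zero. By Allard's compactness theorem \cite{Allard}, $W_j\to\C_j$ as varifolds. The orientations are determined by $\re(e^{-i\theta_j}\Omega)\ge1/2$, so $\int_{W_j}dr\wedge\alpha_j\to|\Sigma_j|$. This proves condition (i) of Proposition~\ref{prop:link}.

Let $e_1,\dots,e_{n-1}$ be a positive orthonormal frame of $\Gamma_j$ at $x$. Suppose it is $C\gamma_0$-close to an orthonormal frame of $T_\omega\Sigma_j$ with orientation $\sigma=\pm1$, where $\omega=\Pi(x)$. Then
\[
1=\re\big(e^{-i\theta}\Omega(\nu,e_1,\dots,e_{n-1})\big)=\sigma\langle\nu,x\rangle+O(\gamma_0+\delta_*+\lambda).
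\]
Since $\langle\nu,x\rangle>0$, we have $\sigma=1$. This proves (ii).

\emph{Step 3: first variation of the slice.} We work after dilation by $r_*^{-1}$, so $|X|=1$ on $\Gamma_j$. Put $\Upsilon:=\re(e^{-i\theta}\Omega)$. The form $e^{-i\theta}\Omega$ is the complex determinant in the unitary frame $(\nu,e_1,\dots,e_{n-1})$. Hence, for every $U\in\R^d$,
\[
\Upsilon(U,e_1,\dots,e_{n-1})=\langle U,\nu\rangle,\qquad
\Upsilon(\nu,e_1,\dots,U,\dots,e_{n-1})=\langle U,e_i\rangle,
\]
where $U$ replaces $e_i$ in the second formula. Let $Y$ be tangent to the sphere, and consider the $(n-2)$-form $\alpha:=\Upsilon(X,Y,\cdot)$ on $\Gamma_j$. Differentiating $X$, $Y$, and $\Upsilon$ in turn gives
\begin{align*}
d\alpha(e_1,\dots,e_{n-1})={}&-(n-1)\Upsilon(Y,e_1,\dots,e_{n-1})\\
&+\sum_i\Upsilon(X,e_1,\dots,D_{e_i}Y,\dots,e_{n-1})+O\big((|\nabla\theta|+\lambda)|Y|\big).
\end{align*}
We have $|X-\nu|\le2|X^\perp|$ and $\langle Y,X\rangle=0$. The right side is therefore
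\[
\Div_{\Gamma_j}Y+O\big(e\,(|Y|+|\nabla^{\Gamma_j}Y|)\big).
\]
Stokes' theorem and \eqref{eq:slice} give (iii), with $C\eps$ in place of $\eps$ and with $b=C\eps^p$.

\emph{Step 4: conclusion.} Proposition~\ref{prop:link} gives $|\Gamma_j|=|\Sigma_j|+O(\eps^{1+\kappa})$. On $N\cap\partial B_{r_*}$ we have $0\le r_*-|X^\top|\le|X^\perp|^2\le Ce^p$. Thus \eqref{eq:slice} implies
\[
r_*^{-n}\int_{N\cap\partial B_{r_*}}|X^\top|=\sum_j|\Gamma_j|+O(\eps^p)=\sum_j|\Sigma_j|+O(\eps^{1+\kappa}).
\]
Since $\sum_j|\Sigma_j|=|S^{n-1}|\,\Theta$, the result follows from Lemma~\ref{lem:radial} and \eqref{eq:J}.
\end{proof}

\subsection{Continuation and uniqueness}
In the setting of Theorem~\ref{thm:graded}, choose $\ell\in2\pi\mathbb Z$ with $\ell>2\sup|\theta|+2$. Reduction modulo $\ell$ is injective on the closure of the range of $\theta$, and the image misses an arc $I_*$. Thus $N_s$ is $\lambda$-admissible whenever $G(N_s)<\infty$ and $e^{-s/2}\le\lambda\le1/10$.

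Without a grading, admissibility must be propagated outward from earlier times. A similar propagation is used in \cite{CS}. We need the following standard consequence of White's regularity theorem.

\begin{lem}\label{lem:white}
Let $\C$ be a multiplicity-one cone with smooth closed embedded link. Suppose that $s_i\to\infty$ and $N_{s_i}\to\C$ as measures. Then $e^{s_i/2}L_t\to\C$ smoothly and with multiplicity one on compact subsets of $\R^d\setminus\{0\}$, uniformly for $T-e^{-s_i}\le t<T$.
\end{lem}
\begin{proof}
Tangent flows are self-similar, so the parabolic rescalings by $e^{s_i/2}$ converge to $\C$ at every negative time. Fix a compact annulus and $\eta>0$. For small $h>0$, the Gaussian integrals of $\C$ with centers near the annulus and time scales in $[h,2h]$ are less than $1+\eta$. For large $i$, the same holds for the rescaled flows at the finitely many times in $[-3,0)$ that are multiples of $h$. By monotonicity, the Gaussian density ratios with centers near the annulus, times in $[-2,0)$, and time scales at most $h$ are less than $1+2\eta$. For small $\eta$, White's theorem \cite[Sections~3 and 4]{White05} bounds the curvature and its derivatives on the annulus, uniformly for times in $[-3/2,0)$. The convergence is therefore smooth and uniform on $[-1,0)$.
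\end{proof}

In the setting of Theorem~\ref{thm:main}, it follows that $\C$ is a minimal Lagrangian cone. Each component of $\C\setminus\{0\}$ has a constant angle $\theta_j$ modulo $\pi$. Thus $\C$ is a regular graded cone for $\ell=\pi$. We take for $I_*$ a closed arc containing no $\theta_j$.

To treat both theorems together, let $\m_s$ and $\m_\infty$ denote the area measures of $N_s$ and $\C$ in Theorem~\ref{thm:main}, and their graded measures in Theorem~\ref{thm:graded}. Given $\lambda_0\le1/10$ and $s_0$ with $e^{-s_0/2}\le\lambda_0$, set
\[
\lambda(s):=\lambda_0e^{(s_0-s)/2},\qquad\eps(s):=G(N_s)+\lambda(s),\qquad E(s):=F(N_s)-\Theta+C_1\lambda(s)^2.
\]

\begin{lem}\label{lem:transport}
For a suitable $C_1$, we have $E>0$, $E\to0$, and $E'\le-\eps^2/4$ almost everywhere on $[s_0,\infty)$. Let $\varphi$ be a smooth test function supported over $B_R$, where $1\le R\le\frac1{2\lambda(s)}-2$. Then, for almost every such $s$,
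\begin{equation}\label{eq:speed}
\Big|\frac{\mathrm d}{\mathrm ds}\int\varphi\rho\dd\m_s\Big|\le C_\varphi(\eps+\eps^2).
\end{equation}
The constants do not depend on $\lambda_0$ or $s_0$.
\end{lem}
\begin{proof}
The normal velocity of $N_s$ in $\R^d$ is $\Phi_1=\Phi+O(\lambda)$, and the derivative of $\rho\dd\mu$ is $-\langle\Phi,\Phi_1\rangle\rho\dd\mu$. Hence $F(N_s)'\le-G^2/2+C\lambda^2$. Since $(\lambda^2)'=-\lambda^2$, a large $C_1$ gives $E'\le-\eps^2/4<0$. Along the given sequence $E\to0$. Therefore $E\to0$ and $E>0$.

For $\varphi=\varphi(X)$, the derivative in \eqref{eq:speed} is $\int_{N_s}\langle D\varphi-\varphi\Phi,\Phi_1\rangle\rho$, which has the stated size. In the graded case, the heat equation for $\theta$ becomes $\partial_s\theta=\Div_\rho\nabla\theta$. This adds the term $-\int_{N_s}\langle\nabla(\partial_\vartheta\varphi(X,\theta)),\nabla\theta\rangle\rho$, whose size is at most $C_\varphi\int_{N_s\cap B_R}(|\nabla\theta|+|\nabla\theta|^2)\rho$. We conclude by \eqref{eq:L2} and \eqref{eq:Lp}.
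\end{proof}

\begin{prop}\label{prop:continuation}
The constants $\lambda_0$ and $s_0$ can be chosen so that, for every $s\ge s_0$, we have $\m(N_s)\in\mathcal U$, the slice $N_s$ is $\lambda(s)$-admissible if $G(N_s)<\infty$, and
\[
\int_s^\infty\eps\dd\sigma\le\frac C{|\log E(s)|},\qquad E(s)\le\frac C{1+s-s_0}.
\]
\end{prop}
\begin{proof}
We first find a weak neighborhood $\mathcal V$ of $\m_\infty$ with the following property. For each $\lambda_0$ and each sufficiently late $s_0$ in the given sequence,
\begin{equation}\label{eq:entry}
\m_\sigma\in\mathcal V\ \text{ for }s_0\le\sigma\le s\quad\Longrightarrow\quad
\begin{cases}\m(N_s)\in\mathcal U,\\ N_s\text{ is }\lambda(s)\text{-admissible if }G(N_s)<\infty.\end{cases}
\end{equation}
In the graded case, take $\mathcal V=\mathcal U$. In the other case, Lemma~\ref{lem:white} and the area-ratio bound give, by contradiction, a neighborhood $\mathcal V$ such that the following holds for large $\sigma$. If $\m_\sigma\in\mathcal V$, then $\m(N_\sigma)\in\mathcal U$ and
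\[
\theta\notin I_*\quad\text{on }L_t\cap\{\eta_*e^{-\sigma/2}\le r\le e^{-\sigma/2}\},\qquad T-e^{-\sigma}\le t<T.
\]
When $\sigma=s_0$ is late in the given sequence, the same lemma allows the outer radius $\lambda_0^{-1}e^{-s_0/2}$. For $s_0\le\sigma\le s$, these annuli cover $\{\eta_*\le e^{s/2}r\le1/\lambda(s)\}$. Taking $t=T-e^{-s}$ proves \eqref{eq:entry}.

Next, suppose that $\m_\sigma\in\mathcal V$ on $[s_0,s_1)$ and that $E(s_0)$ is small. We claim that
\begin{equation}\label{eq:gradient}
\eps\ge cE|\log E|^2\quad\text{on }[s_0,s_1).
\end{equation}
This is clear where $\eps\ge\sqrt E$. Elsewhere $\eps\le\eps_0$ and $|\log\eps|\ge|\log E|/2$. Proposition~\ref{prop:static} and $\lambda\le\eps$ then give $E\le C\eps/|\log\eps|^2\le4C\eps/|\log E|^2$, as claimed. By Lemma~\ref{lem:transport} and \eqref{eq:gradient},
\[
\frac{\mathrm d}{\mathrm ds}\frac1{|\log E|}=\frac{E'}{E|\log E|^2}\le-\frac c4\eps.
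\]
Together with $\eps^2\le-4E'$, this gives
\begin{equation}\label{eq:length}
\int_s^{s_1}(\eps+\eps^2)\dd\sigma\le\frac C{|\log E(s)|}\qquad(s_0\le s<s_1),
\end{equation}
with $C$ independent of $\lambda_0$, $s_0$, and $s_1$.

There are finitely many smooth compactly supported functions $\varphi_l$ and a number $\eta>0$ such that
\[
\Delta(s):=\max_l\Big|\int\varphi_l\rho\dd\m_s-\int\varphi_l\rho\dd\m_\infty\Big|<3\eta\quad\Longrightarrow\quad\m_s\in\mathcal V.
\]
Choose $\lambda_0$ small, and then $s_0$ late in the given sequence. This makes $E(s_0)$ as small as we wish, ensures $\Delta(s_0)<\eta$, and makes \eqref{eq:speed} applicable to each $\varphi_l$. Suppose that $s_1$ is a first time with $\Delta(s_1)=3\eta$. By \eqref{eq:speed} and \eqref{eq:length},
\[
\Delta(s_1)\le\eta+C/|\log E(s_0)|<2\eta,
\]
a contradiction. Hence \eqref{eq:entry}--\eqref{eq:length} apply with $s_1=\infty$. Finally, \eqref{eq:gradient} gives $E'\le-cE^2$, which yields the decay of $E$.
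\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:graded}, and \ref{thm:loja}]
Propositions~\ref{prop:static} and \ref{prop:continuation} give \eqref{eq:loja}, with $A=\lambda_0e^{s_0/2}$, and the first bound in \eqref{eq:rate}. By \eqref{eq:speed} and \eqref{eq:length}, the integral $\int\varphi\rho\dd\m_s$ converges at rate $C_\varphi/\log s$ for every test function. The given sequence identifies the limit as $\int\varphi\rho\dd\m_\infty$. Thus $\m_s\to\m_\infty$, and the second bound in \eqref{eq:rate} holds.

At a time $t<0$, the parabolic rescaling by $e^{s/2}$ is $\sqrt{-t}\,N_{s-\log(-t)}$, which converges to $\C$. So every tangent flow is $\C$. In the setting of Theorem~\ref{thm:main}, Lemma~\ref{lem:white} now applies to every sequence $s_i\to\infty$. This gives the assertions about $L_T$.
\end{proof}

\subsection{Ancient flows}
\begin{proof}[Proof of Corollary~\ref{cor:ancient}]
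Since $\CC^n$ is invariant under dilation, each slice with $G<\infty$ is $\lambda$-admissible for all small $\lambda$. Letting $\lambda\to0$, we obtain Proposition~\ref{prop:static} (for $G<\eps_0$) and \eqref{eq:speed} with $\eps=G$. Put $E:=\Theta-F(N_s)$. Then $E'=G^2$, and $E\to0$ as $s\to-\infty$. If $E$ vanishes at some time, then $N_s$ and its angle are static at all earlier times. Otherwise, \eqref{eq:gradient} gives $(1/|\log E|)'\ge cG$ while $\m(N_s)\in\mathcal U$ and $E$ is small. The first-exit argument of Proposition~\ref{prop:continuation}, run backward from a sufficiently negative $s_i$, shows that $G+G^2$ is integrable near $-\infty$. Convergence follows from \eqref{eq:speed}.
\end{proof}

\section{Examples}\label{sec:examples}
We check that the limits in Corollary~\ref{cor:examples} are regular graded cones.

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In case (a), the links are great spheres, and two links with the same angle are disjoint. This is \eqref{eq:regular}.

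In case (b), we use Neves's theorem \cite[Theorem~A]{Neves07}. It says that each limit of $\m(N_s)$ is a finite sum $\sum_j\|T_j\|\otimes\delta_{\vartheta_j}$, where the $T_j$ are nonzero integral special Lagrangian cones with distinct angles $\vartheta_j$. Their densities at the vertex are at least one and sum to the Gaussian density. Under either hypothesis, we obtain a limit in which each $T_j$ has density less than $2$ at the vertex, and hence at every point.

At a nonzero point of its support, a tangent cone of $T_j$ is the product of a line and a two-dimensional area-minimizing cone. The latter is a union of planes with integer multiplicities. The density at this point is therefore an integer, and so equals one. By Allard's regularity theorem \cite{Allard}, $T_j$ has multiplicity one and a smooth embedded link. The cones over the components of these links satisfy \eqref{eq:regular}, and Theorem~\ref{thm:graded} applies.
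\end{proof}

\end{document}
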